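\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}

\begin{document}
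\title[Counting invariants for all McKay quivers]{Counting invariants for the McKay quivers of all finite subgroups of $SU(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gholampour and Jiang wrote the orbifold Donaldson--Thomas partition function of $\cc^3/G$, for $G\subset SU(2)$, as a product over an ADE root system. We extend their formula to every finite $G\subset SU(3)$. The partition function is a product over a finite set of virtual representations, times a theta function of a scattering diagram with finitely many incoming walls. We obtain this by classifying the categories of modules that are semistable for an attractor parameter: apart from sheaves of points, there are six models. In particular we prove the attractor conjecture for all abelian $G$, extend it to all $G$ containing the centre of $SU(3)$, and show that it does not extend to the nonabelian group of order $21$.
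\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $G\subset SU(3)$ be finite. For a representation $d=\sum d_\rho\rho$ of $G$, let $D_d$ be the Behrend-weighted Euler characteristic of the Hilbert scheme of invariant subschemes $Z\subset\cc^3$ with $H^0(\mathcal O_Z)\cong d$. These are the orbifold Donaldson--Thomas (DT) invariants of $\cc^3/G$, or equivalently the noncommutative DT invariants of the McKay quiver. Their partition function is
$$Z_{DT}^{\cc^3/G}(\bq)=\sum_dD_d\,\bq^d,\qquad \bq^d=\prod_{\rho\in\Irr(G)}q_\rho^{d_\rho}.$$
Let $\delta$ be the regular representation, $q=\bq^\delta$, $N=|\Irr(G)|$, and $M(q)=\prod_{m\geq1}(1-q^m)^{-m}$. For $G\subset SU(2)$ with root system $R$, Gholampour and Jiang \cite[Theorem 1.7]{GJ} obtained
\begin{equation}\label{eq:GJ}
Z_{DT}^{\cc^3/G}(\bq)=M(-q)^N\prod_{\beta\in R}\prod_{m\geq1}\bigl(1-(-q)^m\bq^\beta\bigr)^{-m}.
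\end{equation}

Mozgovoy \cite{Mo} refined this formula. Product formulas were also found for the abelian subgroups of $SO(3)$ by Young \cite{Yo}, and for the even dihedral groups by Mozgovoy and Reineke \cite{MR}. These results, like the vanishing theorem of van Garderen \cite{vG} and the crepant resolution theorem of \cite{BCR}, concern resolutions with fibres of dimension at most one. For $\cc^3/G$ this means that $G$ lies in $SU(2)$ or $SO(3)$, or equivalently that the Euler form on finite dimensional modules vanishes.

For the other groups the wall-crossing factors do not commute. The role of the exponents in \eqref{eq:GJ} is then played by the \emph{attractor invariants} $\Omega(d)$. They are the initial data of the stability scattering diagram, and they determine the invariants in every chamber \cite{KS,Br,AB}. Beaujard, Manschot and Pioline \cite{BMP} conjectured their form for local del Pezzo surfaces. Mozgovoy and Pioline \cite{MP} and Descombes \cite{De} did so for toric threefolds. For quotient singularities the main assertion is the following.

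\begin{conjecture}\label{conj}
Let $G$ be abelian with nonzero Euler form. Then $\Omega(d)=0$ unless $d$ is irreducible or lies in the kernel of the Euler form.
\end{conjecture}

Bousseau, Descombes, Le Floch and Pioline \cite{BDLP} proved this for the scalar group $\mu_3$. Xing \cite{Xi} has recently treated quiver models of the local toric del Pezzo surfaces and of local $\mathrm{PdP}_2$. Here we treat all finite subgroups of $SU(3)$.

\subsection{The main results}
Let $V$ be the representation of $G$ on linear functions, and let $(\ ,\ )$ be the usual inner product on the representation ring $R(G)$. Put
$$\{d,e\}=(d,Ve)-(Vd,e),\qquad \tau(d)=3(d,d)-(Vd,d).$$
The first is the Euler form, and we call the classes in its kernel \emph{central}. The second is a positive definite quadratic form on $R(G)/\zz\delta$.

An \emph{axis} is a line in $\cc^3$ whose pointwise stabilizer $H$ is nontrivial. Then $H\subset SU(2)$, so $R(H)$ is an affine ADE root lattice. We call a class \emph{axial} if it equals $\Ind_H^G\alpha$ for a positive real root $\alpha$. It is \emph{special} if $\alpha+n\alpha$ is a root for some $n\in G$ preserving the axis, and \emph{ordinary} otherwise.

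\begin{thm}\label{thm:attractor}
Let $G\subset SU(3)$ be any finite subgroup and $d\ne0$ a representation.
\begin{enumerate}[i)]
\item If $d\in\zz\delta$, then $\Omega(d)=-N$.
\item If $d$ is axial, then $\Omega(d)=-1$ if it is ordinary and $\Omega(d)=1$ if it is special.
\item For any other $d$ with $\Omega(d)\neq0$ we have $\tau(d)\leq3$. If such a $d$ is central, then $\Omega(d)=2^{3-\tau(d)}$, except that $\Omega(d)=2$ when $\tau(d)=3$ and $2d$ is axial. If it is not central, then
$$\Bigl(\tau(d),\ \Omega(d),\ \sum_\rho d_\rho\,|\{\rho,d\}|\Bigr)\in\{(3,1,0),\ (2,2,0),\ (1,1,2)\}.$$
\item If $d\notin\zz\delta$ is central and $\Omega(d)\ne0$, then for every $n\in\zz$ one of $\pm(d+n\delta)$ is a representation, and its attractor invariant is $\Omega(d)$.
\end{enumerate}
\end{thm}

Let $\rho_0$ be the trivial representation. Define
\begin{align*}
\Delta&=\{\beta\in R(G)\setminus 0:\ \beta\text{ central},\ \beta_{\rho_0}=0,\ \Omega(\delta+\beta)\neq0\},\\
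\Sigma&=\{d:\ d\text{ not central},\ \Omega(d)\neq0\},
\end{align*}
where $\Omega$ is zero on classes that are not representations. In Section \ref{sec:theta} we define a series $\Theta_\Sigma$ by a recursion involving only the Euler form and the numbers $\Omega(d)$, $d\in\Sigma$. It is a theta function of the scattering diagram with these incoming walls.

\begin{thm}\label{thm:main}
For every finite $G\subset SU(3)$ the sets $\Delta$ and $\Sigma$ are finite, $\Delta=-\Delta$, and
$$Z_{DT}^{\cc^3/G}(\bq)=M(-q)^N\prod_{\beta\in\Delta}\prod_{m\geq1}\bigl(1-(-q)^m\bq^\beta\bigr)^{m\,\Omega(\delta+\beta)}\cdot\Theta_\Sigma(\bq).$$
\end{thm}

If $G\subset SU(2)$, then $\tau$ is the Cartan form, which is even. Hence $\Delta=R$, $\Sigma=\emptyset$ and $\Theta_\Sigma=1$, and we recover \eqref{eq:GJ}.

\begin{thm}\label{thm:explicit}
Suppose that the Euler form is nonzero.
\begin{enumerate}[i)]
\item If $G$ is abelian or contains the centre $\mu_3$ of $SU(3)$, then $\Sigma=\Irr(G)$ and $\Omega(\rho)=1$ for all $\rho$. In particular Conjecture \ref{conj} holds.
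\item If $G$ is abelian, then $\Delta$ is the union of the type $A$ root systems induced from the three coordinate axes, and all $\Omega(\delta+\beta)$ equal $-1$. The refined attractor invariant of $d\notin\zz\delta$ is $1$ if $d$ is irreducible, $\LL^{1/2}$ if $d$ is axial, and $0$ otherwise.
\end{enumerate}
\end{thm}

In case i), $\Theta_\Sigma$ thus comes from the cluster scattering diagram \cite{GHKK} of the Euler form. The values in ii) are those predicted in \cite{De}.

For a general nonabelian group we do not give a closed list of the classes that occur in Theorem \ref{thm:attractor} iii). The theorem leaves finitely many candidates up to the symmetry iv), and Remark \ref{rmk:test} decides each of them from the quiver alone.

The proof starts from an identity for the weights of a graded module (Lemma \ref{lem:identity}). The idea of playing attractor stability against a positive quadratic form is due to \cite{BMP}. It is used in \cite{BDLP,Xi} after showing that the arrows of a cut vanish, and our identity needs no cut. The weight sum in it is three times the central charge of a Landau--Ginzburg model, and Lemma \ref{lem:sink} adapts the fact that central charge less than one forces a simple singularity \cite{VW}.

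\subsection{Outline}
Section \ref{sec:mckay} describes the McKay quiver and the modules supported away from the origin. Section \ref{sec:stability} recalls the counting invariants. Section \ref{sec:weights} studies graded modules, and Section \ref{sec:walls} classifies the attractor walls. The three theorems are proved in Section \ref{sec:applications}. Section \ref{sec:example} works out the group of order $21$.

\section{McKay quivers and root systems}\label{sec:mckay}
\subsection{McKay quivers}
The McKay quiver $\Q$ has vertex set $\Irr(G)$ and $(V\rho,\rho')$ arrows $\rho\to\rho'$. It carries a cubic potential $W$ whose Jacobi algebra $A$ is Morita equivalent to $\operatorname{Sym}(V)\rtimes G$ \cite{Gi}. Modules are always finite dimensional, and the \emph{class} of a module is its underlying representation of $G$. Serre duality reads $\Ext^i(E,F)=\Ext^{3-i}(F,E)^*$. A \emph{brick} is a module with $\End=\cc$. A module is \emph{nilpotent} if it is supported at the origin.

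In terms of characters,
\begin{equation}\label{eq:tau}
\tau(d)=\frac1{|G|}\sum_{g\in G}|\chi_d(g)|^2\bigl(3-\operatorname{Re}\chi_V(g)\bigr).
\end{equation}
So $\tau(d)\geq1$ for $d\notin\zz\delta$. If $1\leq\tau(d)\leq3$, then $d$ is primitive modulo $\delta$. Since $V^*-V=\sum(-1)^i\Lambda^iV$, a class is central exactly when its character vanishes on the elements with no nonzero fixed vector.

The torus $T=\cc^*$ scales all arrows with weight one. A brick fixed by $T$ up to isomorphism is \emph{graded}: it has a $\zz$-grading in which the arrows have degree one. Graded modules are nilpotent.

\subsection{Root systems of the axes}
Fix an axis $\cc x$, with pointwise stabilizer $H$ and setwise stabilizer $K$. Let $C$ be the Cartan form on $R(H)$. The group $K/H$ acts faithfully on the axis, so it is cyclic. A generator $\sigma$ acts on $R(H)$ through an automorphism of the finite Dynkin diagram.

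We use the standard facts on folding. The $\sigma$-orbit of a root consists of orthogonal roots, except that in type $A_{2k}$ it may be a pair with $C(\alpha,\sigma\alpha)=-1$. This is the special case. The orbit of a finite root is determined by its projection to the invariant subspace. Distinct orbits have positively proportional projections only if they are such a pair and its sum.

Let $d=\Ind_H^G\alpha$ be axial, and let $m=m(d)$ be the order of the stabilizer of $\alpha$ in $K/H$.

\begin{lem}\label{lem:axial}
\begin{enumerate}[i)]
\item The class $d$ is central, is not in $\zz\delta$, and determines the pair $(\cc x,\alpha)$ up to conjugacy. If $d$ is special, then $2d$ is axial and ordinary. There are no other pairs of distinct proportional axial classes.
\item If $d$ is ordinary, then $\tau(d)=2m$. If $d$ is special, then $\tau(d)=m$ and $m$ is odd.
\item Let $E$ be a brick which is not nilpotent and whose class is not in $\zz\delta$. Then its class is axial, $\Ext^1(E,E)=\cc$, and some invariant polynomial of degree $m$ in the arrows is nonzero at $E$.
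\item Let $\theta$ be a stability parameter with $\theta(d)=0$. There is a $\theta$-semistable module of class $d$ which is not nilpotent. The $\theta$-stable ones which are not nilpotent form at most one $T$-orbit.
\end{enumerate}
\end{lem}
\begin{proof}
i) A nontrivial element fixes at most one line pointwise. So on $H\setminus1$ the character of $d$ is that of $\bar\alpha=\sum_{n\in K/H}n\alpha$, and it vanishes on the elements not conjugate into $H$. The claims follow from the facts on folding.

ii) By \eqref{eq:tau}, $\tau(d)=C(\bar\alpha,\bar\alpha)/|K/H|=C(\alpha,\bar\alpha)$, which is $2m$ or $m$. In the special case $H$ is cyclic of odd order. A lift $n$ of $\sigma$ acts on the axis by a primitive $2m$-th root of unity $\zeta$ and swaps the two eigenlines of $H$ in the normal plane. On that plane $n^2=-\zeta^{-1}$. So $n^{2m}\in H$ acts there by $(-1)^{m+1}$, and $m$ is odd.

iii) The brick $E$ is supported on one orbit $Gx$ with $x\neq0$, and is induced from an $H$-equivariant brick at $x$. Here $H\ne1$, as the class is not in $\zz\delta$. The $H$-invariant coordinate $\ell$ with $\ell(x)=1$ acts on this brick as a scalar. So it is a brick, of some class $\alpha$, for the preprojective algebra $\Pi$ of $H$. For $\Pi$-modules we have \cite{CB1}
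\begin{equation}\label{eq:CB}
C(E_1,E_2)=\hom(E_1,E_2)+\hom(E_2,E_1)-\operatorname{ext}^1(E_1,E_2).
\end{equation}
Since $C(\alpha,\alpha)$ is positive and even, $\alpha$ is a real root and the brick is rigid over $\Pi$. The K\"unneth formula gives $\Ext^1_A(E,E)=\cc$.

Let $e$ be the size of the orbit of $\alpha$. For $h\in H\setminus1$,
$$\tr_E(h\ell^m)=m\sum_{j=0}^{e-1}\xi^j\chi_{\sigma^j\alpha}(h)$$
with $\xi$ a primitive $e$-th root of unity. The roots $\sigma^j\alpha$ are linearly independent modulo the regular representation. So this trace is nonzero for some $h$.

iv) For a positive real root $\alpha$ and a generic parameter in $\alpha^\perp$ there is a stable $\Pi$-module of class $\alpha$, and it is nilpotent (see \cite{CB2} and \cite[Section 4]{GJ}). Semistable ones therefore exist for every parameter in $\alpha^\perp$. Place one at $x$ and induce. By \eqref{eq:CB}, two stable $\Pi$-modules of class $\alpha$ are isomorphic. With i), this gives the second claim.
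\end{proof}

\section{Stability conditions}\label{sec:stability}
\subsection{The counting invariants}
Let $\theta$ be a linear form on $R(G)$. A module $E$ with $\theta(E)=0$ is $\theta$-semistable if $\theta\leq0$ on its submodules. It is stable if the inequality is strict on the proper nonzero ones. We call $\theta\in d^\perp$ \emph{generic} if the only classes it kills are proportional to $d$.

We work with Hodge polynomials of monodromic mixed Hodge structures, as in \cite{DM2}. Thus $-\LL^{1/2}$ is a line element, and the \emph{numerical specialization} is the Euler characteristic, with $\LL^{1/2}\mapsto-1$. In the quantum torus $\bq^d\cdot\bq^e=\LL^{\{d,e\}/2}\bq^{d+e}$, let $\A$ be the generating series of the virtual classes of the stacks of $A$-modules.

Any series with constant term $1$ factors uniquely as $\A_+\A_0\A_-$, where the nonconstant terms of the three factors have $\theta>0$, $\theta=0$ and $\theta<0$. For generic $\theta$ write
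\begin{equation}\label{eq:BPS}
\A_0=\Exp\Bigl(\sum_{\theta(e)=0}\frac{\Omega^{\rm ref}_\theta(e)}{\LL^{1/2}-\LL^{-1/2}}\,\bq^e\Bigr).
\end{equation}
By Davison and Meinhardt \cite{DM2}, $\Omega_\theta^{\rm ref}(e)$ is the class of $H_c^*(\M_e,\mathcal{BPS})$, where $\M_e$ is the coarse moduli space of semistable $A$-modules. The self-dual perverse sheaf $\mathcal{BPS}$ is obtained by applying the vanishing cycle functor of $\tr W$ to the intersection complex of the moduli space of $\Q$-representations. It is zero if no $\Q$-representation of class $e$ is stable. The numerical specialization is the BPS invariant of Joyce and Song \cite{JS}.

\subsection{Attractor invariants and the partition function}\label{sec:theta}
Put $\theta_d(e)=\{e,d\}=((V-V^*)d,e)$.

\begin{defn}
An \emph{attractor parameter} for the ray through $d$ is $\theta=\theta_d+\epsilon\eta$, with $\eta\in d^\perp$ generic and $\epsilon>0$ infinitesimal. We write $\Omega^{\rm ref}(d)=\Omega_\theta^{\rm ref}(d)$, and $\Omega(d)$ for its numerical specialization.
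\end{defn}

In each fixed dimension $\theta$ can be replaced by a rational parameter. The attractor invariants do not depend on $\eta$ \cite{KS,AB}: varying $\eta$ only reorders classes $e$ with $\{e,d\}=0$, and no commutator of these has degree $d$. If $d$ is central, every generic $\theta$ is an attractor parameter.

The coefficient of $\bq^d$ in $\A$ is $\Omega^{\rm ref}(d)/(\LL^{1/2}-\LL^{-1/2})$ plus an expression in the coefficients of smaller degree. So any prescribed attractor invariants come from a unique series, which is computed recursively.

Let $S(\bq^d)=\LL^{d_{\rho_0}}\bq^d$. Define $\mathcal Z(\A)$ by multiplying the coefficient of $\bq^d$ in $S(\A)\A^{-1}$ by $\LL^{-d_{\rho_0}/2}$ and specializing. The framed wall-crossing formula (see \cite{MP}) says that
$$Z_{DT}^{\cc^3/G}=\mathcal Z(\A).$$
We define $\Theta_\Sigma=\mathcal Z(\mathcal B)$, where $\mathcal B$ is the series whose attractor invariants are the integers $\Omega(d)$ for $d\in\Sigma$ and zero otherwise.

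\begin{lem}\label{lem:factor}
$\displaystyle Z_{DT}^{\cc^3/G}=\Theta_\Sigma\cdot\prod_{d\ \mathrm{central}}\bigl(1-(-1)^{d_{\rho_0}}\bq^d\bigr)^{d_{\rho_0}\Omega(d)}$.
\end{lem}
\begin{proof}
The elements $\bq^d/(\LL^{1/2}-\LL^{-1/2})$ span a Lie algebra over the coefficients that are regular at the numerical specialization. Its group is closed under the above factorization. It acts on the series with regular coefficients by $f\mapsto S(g)fg^{-1}$. Both operations commute with specialization, so $\mathcal Z$ depends only on the numerical attractor invariants.

Multiplying a series by the right hand side of \eqref{eq:BPS}, summed over central classes, adds the corresponding attractor invariants. It multiplies $\mathcal Z$ by the stated product.
\end{proof}

\subsection{Local quivers}\label{sec:local}
We use the following standard description of a neighbourhood of a polystable module $P=\bigoplus E_i^{\oplus n_i}$; see \cite{DM2,To}. The Luna slice at $P$ is the representation space of a quiver with vertices $E_i$, and $\tr W$ restricts to the trace of a potential. A formal change of arrows splits off a nondegenerate quadratic part. What remains is the \emph{local quiver}, whose arrows are bases of the spaces $\Ext^1_A(E_i,E_j)$, with a potential of order at least three.

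The nilpotent modules over its Jacobi algebra form the extension closure of the $E_i$. The formal neighbourhood of $P$ and the stalk of $\mathcal{BPS}$ at $P$ are those of the local quiver at the origin. Here the Thom--Sebastiani theorem removes the quadratic part, and Artin approximation allows formal changes of arrows. If the $E_i$ are graded, then the whole construction is graded and the potential has weight $3$.

\section{Weights of graded modules}\label{sec:weights}
In this section and the next we fix a ray not containing $\delta$ and an attractor parameter for it. Let $\C$ be the category of semistable modules with class on this ray. An object of $\C$ of class $d$ is $\theta_d$-semistable.

\subsection{The weight identity}
Let $E=\bigoplus E_k\in\C$ be graded of class $d$. Let $T$ act on the space $\Rep_d(\Q)$ so that the component $E_k\to E_l$ of an arrow has weight $1+k-l$. This is the scaling action composed with a change of basis, and it fixes $E$. Let $r_1,\dots,r_n$ be the weights on $\Ext^1_A(E,E)$, and set
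$$c(E)=\sum_{j=1}^n(3-2r_j),\qquad s(E)=-\sum_{k\in\zz}\theta_d(E_{\geq k}).$$
Each $E_{\geq k}$ is a submodule, so $s(E)$ is a nonnegative integer.

\begin{lem}\label{lem:identity}
Suppose that $E$ is a brick or a sum of two nonisomorphic stable modules. Then
\begin{equation}\label{eq:identity}
c(E)+\tau(d)+2s(E)=3\dim\End(E).
\end{equation}
If $s(E)\leq1$, then $\sum_\rho d_\rho|\theta_d(\rho)|=2s(E)$.
\end{lem}
\begin{proof}
Let $U$ be a graded complement to the tangent space of the orbit of $E$ in $\Rep_d(\Q)$. The Hessian of $\tr W$ on $U$ has kernel $\Ext^1_A(E,E)$ and pairs the weights $r$ and $3-r$. So $c(E)$ may be computed on $U$. We have $\dim U=(Vd,d)-(d,d)+\dim\End(E)$. The weights on $\End_G(E)$ sum to zero, and $\End(E)$ has weight zero. So the weights on $U$ sum to
$$\sum_{k,l}(1+k-l)(VE_k,E_l)=(Vd,d)-\sum_kk\,\theta_d(E_k)=(Vd,d)+s(E).$$
This gives \eqref{eq:identity}.

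If $\theta_d$ vanishes on $E_{\geq k}$ and $E_{\geq k+1}$, then $E_k$ is semisimple and $\theta_d$-semistable, so $\theta_d$ kills its constituents. This settles the case $s=0$. If $s=1$, it applies to all but two consecutive pieces $E_{k-1},E_k$, which form a semistable subquotient. The values of $\theta_d$ on the constituents of $E_k$ are then nonpositive with sum $-1$. On those of $E_{k-1}$ they are nonnegative with sum $1$.
\end{proof}

\subsection{Standard bricks}
Let $E\in\C$ be a graded brick of class $d$. Near $E$ the moduli space of bricks is the critical locus of a function $f$ on $\Ext^1_A(E,E)$, of weight $3$ and order at least three. A nonzero critical point whose nonzero coordinates all have positive weight will be called \emph{outgoing}. It gives a brick $E'\in\C$ whose orbit $t\cdot E'$ is nonconstant and tends to $E$ as $t\to0$.

\begin{lem}\label{lem:sink}
If there is no outgoing point, then all $r_j$ equal $1$, the function $f$ is a cubic form with an isolated critical point, and $n+\tau(d)+2s(E)=3$.
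\end{lem}
\begin{proof}
Let $r\geq2$ and restrict the partial derivatives of $f$ to the subspace of weights $\geq r$. Their only common zero is the origin. The derivative $\partial_jf$ has weight $3-r_j$ and order at least two, so it restricts to zero unless $r_j\leq3-2r$. Therefore
$$\#\{j:r_j\leq3-2r\}\geq\#\{j:r_j\geq r\}.$$
Starting from the largest weight, we can thus match each coordinate of weight $r\geq2$ with its own coordinate of weight at most $3-2r$.

A matched pair contributes at least $2r\geq4$ to $c(E)$. An unmatched coordinate of weight $\leq0$ contributes at least $3$, and a coordinate of weight $1$ contributes $1$. But $c(E)\leq2$ by \eqref{eq:identity}. So all the weights are $1$ and $c(E)=n$.
\end{proof}

\begin{lem}\label{lem:line}
Suppose that some outgoing point $E'$ is not nilpotent. Then $d$ is axial. If $d$ is ordinary, then $n=1$, the weight is $m$, and $f=0$. If $d$ is special, then $f=xy^2$ in suitable coordinates of weights $m$ and $(3-m)/2$.
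\end{lem}
\begin{proof}
By Lemma \ref{lem:axial}, $d$ is axial, so $s(E)=0$. Number the coordinates so that the first has the least weight among those that are nonzero at $E'$. The invariant of degree $m$ in Lemma \ref{lem:axial} iii) shows that $0<r_1\leq m$.

The Hessian of $f$ at $t\cdot E'$ has corank one. Its kernel is tangent to the orbit, so it has nonzero first coordinate. Hence the minor obtained by deleting the first row and column is nonzero. This minor has order
$$\sum_{j\geq2}(3-2r_j)=2r_1-\tau(d)$$
in $t$, by \eqref{eq:identity}. Every entry of the Hessian has order at least $r_1$. Therefore
$$\tau(d)\leq(3-n)r_1,\quad\text{with equality if }n=1.$$
If $\tau(d)=2m$, this forces $n=1$ and $r_1=m$, and then $f=0$.

If $\tau(d)=m$ is odd, it forces $n=2$ and $r_1=m$. Then \eqref{eq:identity} gives $r_2=(3-m)/2$. The orbit closure is the first coordinate axis, after a linear change of coordinates if $m=1$. So $f=y^2\varphi(x,y)$, where $\varphi(x,0)$ is nonzero of weight $m$. We take $\varphi$ as the new $x$.
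\end{proof}

We call a graded brick \emph{isolated} in the situation of Lemma \ref{lem:sink}, \emph{axial} in that of Lemma \ref{lem:line}, and \emph{standard} in either. The reduced moduli space near a standard brick is a point or the closure of the orbit of $E'$. So \emph{no other nilpotent brick lies near a standard one}.

\begin{lem}\label{lem:potential}
The local quiver of a standard stable module has no loop, or one loop with potential $x^3$ or $0$, or two loops with potential $x^3+y^3$ or $xy^2$.
\end{lem}
\begin{proof}
The abelianization of the potential is $f$, and a cubic potential in at most two letters is determined by its abelianization. Only the special axial case needs more. There the potential is $xy^2$ plus longer words. Every cyclic word of length at least four containing $y$ lies, up to commutators, in the ideal generated by $y^2$ and $xy+yx$. So successive graded changes of arrows bring the potential to the form $xy^2+g(x)$. As the critical point of $f$ is not isolated, $g=0$.
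\end{proof}

\section{Classification of the attractor walls}\label{sec:walls}
\subsection{Following the torus action}
The space $\M_e$ is projective over an affine cone. Every point has a limit as $t\to0$, and the nilpotent points are exactly those with a limit as $t\to\infty$. The fixed points are the sums of graded stable modules. The weight of an equivariant ample line bundle gives a \emph{height} on the fixed points. It takes finitely many values, and it increases strictly from the limit at $0$ to the limit at $\infty$ of a nonconstant orbit.

Call a fixed point \emph{repelling} if it is not the limit at $\infty$ of a nonconstant orbit. If $E$ is standard and stable, then $E^{\oplus j}$ is repelling. Indeed, the reduced local ring at this point is generated by traces of words of positive weight. For the potential $xy^2$ this holds because $y$ generates a square-zero ideal in the Jacobi algebra.

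Call a graded brick in $\C$ \emph{elementary} if it is stable or is an extension of two nonisomorphic stable modules.

\begin{lem}\label{lem:flow}
Suppose that each fixed point of $\M_e$ is stable, or a sum of two nonisomorphic stable modules, or repelling. Then every elementary brick of class $e$ is standard.
\end{lem}
\begin{proof}
At a fixed point $E\oplus F$ with $E\not\cong F$ stable, the local quiver has dimension vector $(1,1)$. A nearby brick has a nonzero arrow between the two vertices. So it is stable in one of the two chambers of the local quiver. The two resulting fine moduli spaces are projective over a neighbourhood of $E\oplus F$, with central fibres $\pp\Ext^1(E,F)$ and $\pp\Ext^1(F,E)$.

Suppose that some elementary brick is not standard. Choose one, $B$, whose image $P\in\M_e$ has maximal height. If $B$ lies in a central fibre of positive dimension, then no fixed point of this fibre is standard. In that case we choose $B$ so that no nonconstant orbit in the fibre tends to it as $t\to0$.

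By Lemmas \ref{lem:sink} and \ref{lem:line}, $B$ has a nilpotent outgoing point $B'$. By the choice of $B$, the image of $B'$ in $\M_e$ is not $P$. So the orbit of this image is nonconstant, and its limit $P'$ at $\infty$ is higher than $P$ and is not repelling. Thus $P'$ is stable or a sum of two nonisomorphic stable modules. In both cases $t\cdot B'$ converges to an elementary brick over $P'$ as $t\to\infty$. That brick has other nilpotent bricks arbitrarily near it, so it is not standard. This contradicts maximality.
\end{proof}

\subsection{The six models}
\begin{thm}\label{thm:six}
Suppose that $\C\neq0$, and let $d$ be the smallest class of a nonzero object. All graded stable modules in $\C$ have class $d$, and their local quiver is one of the following.
$$\begin{array}{c|l|c|c|c}
\text{model}&\text{quiver and potential}&\tau(d)&\Omega(d)&\Omega(2d)\\\hline
A_1&\text{one vertex, no arrow}&3\text{ or }1&1&0\\
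A_2&\text{one loop, }x^3&2&2&0\\
D_4&\text{two loops, }x^3+y^3&1&4&-1\\
A_\infty&\text{one loop, }0&2m&-1&0\\
D_\infty&\text{two loops, }xy^2&m&1&-1\\
2A_1&\text{two vertices, one $2$-cycle, }0&3&2&-1
\end{array}$$
The refined attractor invariants on the ray are the refined BPS invariants of the model. They vanish outside the nonzero entries of the table, and each entry $-1$ refines to $\LL^{1/2}$.
\end{thm}
\begin{proof}
\emph{Step 1: one graded stable module.} All objects of class $d$ are stable. Some are graded, and by Lemma \ref{lem:flow} the graded ones are standard. Let $E$ be one of them. If $\C$ has no other graded stable module, Lemma \ref{lem:potential} gives one of the first five models.

\emph{Step 2: a second one.} Otherwise let $F\not\cong E$ be graded stable of least class $\lambda d$, where $\lambda\geq1$. Consider a strictly semistable fixed point of class at most $(1+\lambda)d$. It is a power of $E$, or it has exactly two summands, of classes $d$ and $\lambda d$. If these two are isomorphic, they have class $d$ and the point is repelling. So Lemma \ref{lem:flow} applies: $F$ is standard, and so is every graded nonsplit extension between $E$ and $F$.

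Subtract \eqref{eq:identity} for $E$ and for $F$ from \eqref{eq:identity} for $E\oplus F$. Since $s(E\oplus F)\geq s(E)+s(F)$, the weights $r$ on $\Ext^1(E,F)\oplus\Ext^1(F,E)$ satisfy
\begin{equation}\label{eq:cross}
\sum(3-2r)\leq-2\lambda\tau(d)<0,
\end{equation}
and the first inequality is an equality if $d$ is central. The two Ext groups have the same dimension, because $\{d,\lambda d\}=0$. So both are nonzero.

Let $B$ be a graded nonsplit extension. It is standard, so both Ext groups have dimension one. Its class has $\tau\geq4$, so $B$ is axial and $d$ is central. Let $a,b$ be the two arrows between $E$ and $F$. By \eqref{eq:cross}, the cycle $ab$ has weight $3+\lambda\tau(d)\geq4$.

We claim that all loops at $E$ and $F$ have nonnegative weight. This is clear if both modules are isolated. If one is axial, then Lemma \ref{lem:axial} i), applied to it and to $B$, shows that $\lambda=1$ and $d$ is special. By Lemma \ref{lem:axial} iv) the other is isolated. So $m=\tau(d)\leq3$, which proves the claim.

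A chart at $B$ is given by $a=1$. Its coordinates are the loops and $b$, which now has weight at least $4$. A quadratic term of the potential in this chart would contain $b$, and so would have weight greater than $3$. Hence $\Ext^1(B,B)$ has the weights of $b$ and of all the loops. By Lemma \ref{lem:line}, an axial brick with a weight $\geq4$ has no other nonnegative weight. So there are no loops, and the class of $B$ is ordinary.

Lemma \ref{lem:sink} now gives $\tau(d)=\tau(\lambda d)=3$. Thus $\lambda=1$, the cycle $ab$ has weight $6$, and the potential is zero. The points with $ab\neq0$ form an orbit of stable modules of class $2d$. They are not nilpotent and they tend to $E\oplus F$.

\emph{Step 3: there is no third one.} Let $F'$ be a further graded stable module of least class. If it has class $d$, Step 2 gives a second orbit of class $2d$, tending to $E\oplus F'$. This contradicts Lemma \ref{lem:axial} iv).

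Otherwise the strictly semistable fixed points in the class of $F'$ have the form $E^{\oplus i}\oplus F^{\oplus j}$ and are repelling. So $F'$ is standard, and it is axial because $\tau>3$. By Lemma \ref{lem:axial} i) its class is $2d$, and again Lemma \ref{lem:axial} iv) is contradicted.

\emph{Step 4: the invariants.} Each $\M_{kd}$ has finitely many fixed points, all repelling, and $T$ contracts it onto them. So $H^*(\M_{kd},\mathcal{BPS})$ is the sum of the stalks at these points. The same holds for the model, with all its arrows in weight one. By Section \ref{sec:local} and duality, the refined invariants agree.

For zero potential they are read off from the moduli spaces of simple representations, which have closure a point or an affine line. For $x^3$ the only nonzero invariant is in dimension one \cite{DM1}.

Write $(z)_n=\prod_{i=1}^n(1-z^i)$. For $xy^2$, dimensional reduction in $x$ leaves the equation $y^2=0$. Summing over the matrices with $i$ Jordan blocks of size two and $j$ of size one, we find the generating series
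$$\sum_{i\geq0}\frac{t^{2i}}{(\LL^{-1})_i}\cdot\sum_{j\geq0}\frac{\LL^{-j^2/2}\,t^j}{(\LL^{-1})_j}=\Exp\Bigl(\frac{t+\LL^{1/2}t^2}{\LL^{1/2}-\LL^{-1/2}}\Bigr).$$

For $x^3+y^3$, write the class of the vanishing cohomology of $x^3$ as $-(u+v)$, with line elements satisfying $uv=\LL$. The series of $x^3$ is
$$\Exp\Bigl(\frac{(u+v)t}{1-\LL}\Bigr)=\sum_n\frac{h_nt^n}{(\LL)_n},$$
where the $h_n(u,v)$ are the Rogers--Szeg\H{o} polynomials. The Thom--Sebastiani theorem and the $q$-Mehler formula \cite{Ca} give the series of $x^3+y^3$:
$$\sum_n\frac{h_n^2\,(-\LL^{-1/2}t)^n}{(\LL)_n}=\Exp\Bigl(\frac{\LL^{-1}(u+v)^2\,t+\LL^{1/2}t^2}{\LL^{1/2}-\LL^{-1/2}}\Bigr).$$
This completes the table.
\end{proof}

\section{Applications of the classification}\label{sec:applications}
\subsection{Proof of Theorems \ref{thm:attractor} and \ref{thm:main}}
For generic $\theta\in\delta^\perp$, the moduli space $Y$ of stable modules of class $\delta$ is a projective crepant resolution of $\cc^3/G$. There is a derived equivalence sending $\mathcal O_y$ to the corresponding module $Z_y$ \cite{BKR,CI}. The next lemma is a variant of the support argument of \cite{BKR}.

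\begin{lem}\label{lem:support}
If $E\neq0$ has central class, the groups $\Ext^i(E,Z_y)$, for $y\in Y$, do not all lie in two fixed consecutive degrees.
\end{lem}
\begin{proof}
Otherwise the complex on $Y$ corresponding to $E$ is locally a two-term complex of free sheaves. Its support is compact, so it is a shift of a sheaf supported on a nonzero effective exceptional divisor $D$. By the negativity lemma, $D\cdot\Gamma\neq0$ for some compact curve $\Gamma$. Then $E$ pairs nontrivially with $\mathcal O_\Gamma$, so its class is not central.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:attractor}]
i) A stable module with class in $\zz\delta$ which is not one of the $Z_y$ has no maps to or from any $Z_y$. This contradicts Lemma \ref{lem:support}. So the semistable modules are the zero-dimensional sheaves on $Y$. By \cite[Section 6.3]{JS} their invariants equal $-\chi(Y)=-N$.

ii) and iii) We locate the axial classes in Theorem \ref{thm:six}, using Lemma \ref{lem:axial} i) and iv). A ray with an axial class has $\C\neq0$, and the moduli space of that class is infinite.
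\begin{itemize}
\item In the models $A_1$ and $A_2$ each $\M_{kd}$ is a point, so there is no axial class.
\item In $A_\infty$ the only axial class is $d$, and it is ordinary.
\item In $D_\infty$ the axial classes are $d$, which is special, and $2d$.
\item In $2A_1$ the only axial class is $2d$, and it is ordinary.
\item The same holds in $D_4$. Indeed, the algebra with relations $x^2=y^2=0$ has two-dimensional simple modules near the origin. The corresponding stable modules are not nilpotent, since all fixed points are repelling. So $2d$ is axial, and it is ordinary because $\tau(2d)=4$ is even.
\end{itemize}
In particular only $A_1$ and $A_2$ occur on a noncentral ray. On a central ray $s=0$, so there $A_1$ has $\tau=3$. Both statements now follow from the table and Lemmas \ref{lem:identity} and \ref{lem:sink}.

iv) For axial classes this follows from ii), since the real roots are stable under sign change and under translation by the regular representation of $H$. So assume $\tau(d)\leq3$. Then $L=\zz d+\zz\delta$ is saturated in $R(G)$.

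Choose $\theta_1$ with integral kernel $L$, and work in the abelian category of $\theta_1$-semistable modules. Give it the slope $\mu(ad+b\delta)=-a/\dim(ad+b\delta)$. For each class in $L$, slope stability in this category is stability for a generic parameter near $\theta_1$, hence for an attractor parameter. So there is a stable $E$ of class $d$, and we may take the $Z_y$ to be the stable objects of class $\delta$.

As $\mu(E)<0=\mu(Z_y)$, we have $\Ext^3(E,Z_y)=\Hom(Z_y,E)^*=0$. By Lemma \ref{lem:support}, some $\Hom(E,Z_y)$ is nonzero and some $\Ext^1(Z_{y'},E)$ is nonzero. We use the following remark three times: a class whose slope lies between those of two positive classes forming a basis of $L$ is a nonnegative integer combination of them.

First take a nonsplit extension of $Z_{y'}$ by $E$. A proper subobject of slope at least $\mu(d+\delta)$ has slope at most $0$, so its class is a multiple of $\delta$. It then meets $E$ trivially and splits the extension. Hence the extension is stable.

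Next take a nonzero map $E\to Z_y$. The slope of its image lies between $\mu(d)$ and $0$, so the map is surjective or injective.

If it is surjective, a subobject of the kernel with slope at least $\mu(d-\delta)$ has slope less than $\mu(d)$, so it is the whole kernel. Thus the kernel is stable. Dually, if the map is injective, its cokernel is stable.

So $d+\delta$ and one of $\pm(d-\delta)$ carry stable modules. These classes are primitive, so their invariants are nonzero by Theorem \ref{thm:six}. By iii) they equal $\Omega(d)$. Iterating gives iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Modulo $\delta$ there are finitely many axial classes and finitely many classes with $\tau\leq3$. So $\Delta$ is finite, and it is symmetric by iv). For noncentral $d$, the sum $\sum_\rho(d+n\delta)_\rho|\{\rho,d\}|$ tends to infinity with $n$. So $\Sigma$ is finite by iii). The formula follows from Lemma \ref{lem:factor}, i) and iv).
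\end{proof}

\begin{rmk}\label{rmk:test}
Suppose that $1\leq\tau(d)\leq3$ and $d$ is not axial. Let $\mathcal N$ be the smooth moduli space of $\Q$-representations of class $d$, without relations, that are stable for an attractor parameter. By Theorem \ref{thm:six}, the critical locus of $\tr W$ on $\mathcal N$ is finite of length $\Omega(d)$. Its Koszul resolution shows that
$$\sum_p(-z^3)^p\,\chi_T(\mathcal N,\Lambda^pT_{\mathcal N})$$
is a polynomial with value $\Omega(d)$ at $z=1$. Here $z$ is the weight of the matrix entries of the arrows. Thus the finite data in Theorem \ref{thm:main} can be computed from the character table of $G$ and the character of $V$.
\end{rmk}

\subsection{Abelian groups}\label{sec:abelian}
We prove Theorem \ref{thm:explicit} for abelian $G$. Write $V=L_1+L_2+L_3$. No $L_i$ is trivial, since the Euler form is nonzero. Any two of them generate the character group, and
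$$2\tau(d)=\sum_{i=1}^3\|d-L_id\|^2.$$
Each term is even. Suppose that $1\leq\tau(d)\leq3$. If $d=L_3d$, then the other two terms are squared norms of nonzero $L_3$-invariant classes of dimension zero. Each is then at least $4$, which is too large. By symmetry no term vanishes, so all three equal $2$. Thus, for each $i$, the function $\rho\mapsto d_\rho$ rises by one along one arrow of type $i$, falls by one along another, and is constant along the rest.

The quiver triangulates a real torus, and each triangle has one arrow of each type. A triangle contains either none of our six arrows, or one rising and one falling arrow. So the six arrows form disjoint even cycles in the dual hexagonal graph. Two triangles share two arrows only if some $L_i$ is trivial, so there is a single cycle of length six. The type of each falling arrow differs from those of its two rising neighbours. Hence the types around the cycle are $i,j,k,i,j,k$, and it bounds one hexagon. It follows that $d=n\delta\pm\rho$ for a character $\rho$.

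Such a class is not central, as $\chi_\rho$ vanishes nowhere. If $\Omega(d)\neq0$, then $\theta_d$ kills the constituents of $d$, by Theorem \ref{thm:attractor} iii). It also kills $\rho$. For $n\geq1$ this would give $\theta_d=0$. So $d=\rho$.

There is no loop at $\rho$, so its ray has model $A_1$. The axes are coordinate axes, and $G$ acts trivially on their root systems. So every ray with an axial class has model $A_\infty$. This proves ii), and i) for abelian $G$. \qed

\subsection{Groups containing the centre}
Suppose that $\mu_3\subset G$. Colour the irreducible representations by their central characters in $\zz/3$, so that the arrows raise the colour by one. There are no loops or $2$-cycles, so each $\rho$ lies in $\Sigma$ and has $\Omega(\rho)=1$. Let $d\in\Sigma$. We show that $d$ is irreducible.

\emph{The case $\tau(d)\geq2$.} Here $\theta_d$ kills the constituents of $d$. So there is a stable module $E$ of class $d$ for every generic parameter. Take the parameter close to $\vartheta\circ\Res$, where $\vartheta$ is an attractor parameter for the class $\Res d$ of $\mu_3$. The Harder--Narasimhan filtration of $\Res E$ is $G$-invariant, so $\Res E$ is $\vartheta$-semistable. By Section \ref{sec:abelian}, $\Res d$ is a multiple of a character or of the regular representation. In the first case all arrows vanish on $E$, so $d$ is irreducible.

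In the second case we may take $\vartheta$ in the chamber of the $\mu_3$-Hilbert scheme $K_{\pp^2}$. Then $E$ corresponds to a zero-dimensional equivariant sheaf $\mathcal F$ on $K_{\pp^2}$. Put $U_i=H^0(\mathcal F(i))$, so that $d=U_0+U_1+U_2$. The Koszul complex gives
$$U_{i+3}-U_i=VU_{i+2}-V^*U_{i+1}.$$
So the colour $0$ part of $(V-V^*)d$ is $U_3-U_0$. It has no constituent in common with $U_0$, so $U_3$ contains $U_0$. The dimensions agree, so $U_3=U_0$. Now $d=U_1+U_2+U_3$, and the same argument gives $U_4=U_1$ and then $U_5=U_2$. Thus $d$ is central, a contradiction.

\emph{The case $\tau(d)=1$.} Let $d_0,d_1,d_2$ be the colour components of $d$. Then
$$2=\sum_{i\in\zz/3}\bigl(3\|d_i\|^2+3\|d_{i+1}\|^2-2(Vd_i,d_{i+1})\bigr).$$
Each term is a nonnegative integer, since $|\chi_V|\leq3$. So one of them vanishes. As $|\chi_V|=3$ only on $\mu_3$, this gives $d=\kappa\delta+x$, where $\kappa\in\mathbb Q_{\geq0}$ and $x$ is a rational class of a single colour. Then $\|x\|^2=1/3$, so $\kappa\notin\zz$. Looking at $\rho_0$ and at $V$, we see that $x$ has colour $0$ and $3\kappa\in\zz$.

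Every irreducible representation of colour $1$ or $2$ occurs in $d$, and $(V-V^*)d=Vx-V^*x$. By the proof of Lemma \ref{lem:identity}, $\theta_d$ is nonzero on exactly two constituents of $d$. They have multiplicity one and lie in consecutive degrees, hence have consecutive colours, and $\theta_d=1$ on the first. So $Vx=\rho$ is irreducible with $\kappa\dim\rho=1$. This forces $\kappa=1/3$, $\dim\rho=3$ and $\dim x=1$.

Now $3x_\pi\equiv-\dim\pi\pmod 3$ for every $\pi\in\Irr(G/\mu_3)$, and $\|3x\|^2=3$. Hence $G/\mu_3$ has exactly three irreducible representations $\rho_0,\pi,\pi'$ of dimension prime to $3$, and $3x=-\rho_0\pm\pi\pm\pi'$. Since $\dim 3x=3$, there are two possibilities up to order.

If $3x=-\rho_0+\pi-\pi'$, then $\dim\pi\geq5$. But $(3x,V^*\rho)=3$, so $\pi$ occurs at least three times in the nine-dimensional representation $V^*\rho$. This is impossible.

If $3x=-\rho_0+\pi+\pi'$, then $\dim\pi=\dim\pi'=2$. So $G/\mu_3$ is perfect, and its image under $\pi$ is the binary icosahedral group. That group has an irreducible representation of dimension $5$, a contradiction. This completes the proof of Theorem \ref{thm:explicit}. \qed

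\section{An example}\label{sec:example}
Let $G$ be the group of order $21$ generated by $\operatorname{diag}(\zeta,\zeta^2,\zeta^4)$, with $\zeta=e^{2\pi i/7}$, and the cyclic permutation of the coordinates. Its irreducible representations are three characters $\rho_0,\rho_1,\rho_2$ together with $V$ and $V^*$. The quiver is given by
$$V\rho_i=V,\qquad VV=V+2V^*,\qquad VV^*=\rho_0+\rho_1+\rho_2+V+V^*.$$
For $d=\sum c_j\rho_j+aV+bV^*$, put $c=\sum c_j$ and $w=\sum c_je^{2\pi ij/3}$. Then
\begin{gather*}
\tau(d)=\tfrac12\bigl((a-c)^2+(b-c)^2+3(a-b)^2\bigr)+2|w|^2,\\
\theta_d(\rho_j)=b-a,\qquad\theta_d(V)=c-b,\qquad\theta_d(V^*)=a-c.
\end{gather*}

The central classes are those with $a=b=c$. Such a class has $1\leq\tau\leq3$ only if $|w|=1$. These are the classes induced from the real roots of the axis $\cc(1,1,1)$, which is the only axis up to conjugacy. So $\Delta$ is a root system of type $A_2$, and all its exponents are $-1$.

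For a noncentral class, Theorem \ref{thm:attractor} iii) constrains the number
$$c\,|b-a|+a\,|c-b|+b\,|a-c|.$$
If it is zero, then only one of $a,b,c$ is nonzero, and $\tau\leq3$ makes $d$ irreducible. If $\tau=1$, then $w=0$ and $a=b=c\pm1$. The number is then $2$ only for $d=V+V^*$. This class does occur: the module in which only the arrow $V^*\to V$ is nonzero is $\theta_d$-stable. So $\Sigma$ consists of the following classes.
$$\begin{array}{c|cccccc}
d&\rho_0&\rho_1&\rho_2&V&V^*&V+V^*\\\hline
\tau(d)&3&3&3&2&2&1\\
\Omega(d)&1&1&1&2&2&1
\end{array}$$
All three noncentral cases of Theorem \ref{thm:attractor} iii) appear. The last column shows that Conjecture \ref{conj} does not extend to this group.

With $t_j=q_{\rho_j}q_Vq_{V^*}$, Theorem \ref{thm:main} reads
$$Z_{DT}^{\cc^3/G}(\bq)=M(-q)^5\prod_{t\in\{t_1,\,t_2,\,t_1t_2\}}\ \prod_{m\geq1}\bigl(1-t(-q)^m\bigr)^{-m}\bigl(1-t^{-1}(-q)^m\bigr)^{-m}\cdot\Theta_\Sigma(\bq).$$

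\end{document}
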